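\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\BB}{\mathbb B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
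\newcommand{\Li}{{L^\infty}}

\begin{document}

\title[Ergodic and mixing properties of stochastic SQG equations]
{Ergodic and mixing properties of the critical and slightly supercritical
SQG equations with a degenerate multiplicative Gaussian noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the surface quasi-geostrophic equation with critical
dissipation, driven by a white-in-time noise in as few as four directions, has
a unique invariant measure. The law of every solution approaches it at the
rate $\exp\{-c(\log t)^2\}$, in the Wasserstein distance of every Sobolev norm.
No smallness is assumed, and the noise may be additive or depend on the
solution in a Lipschitz way. The result persists, with a rate that is still
faster than every power, for the supercritical dissipation
$|\nabla|/\log^a(e+|\nabla|)$ with $a<1/2$. The subcritical equation with
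sufficiently many forced modes was treated by R\"ockner, Zhu and Zhu
[\emph{Ann. Probab.} 43, 1202--1273, 2015]. The main difficulty is that the
available bound on the Jacobian is doubly exponential and gives no moments.
We therefore use only the almost sure injectivity of a Malliavin matrix.
\end{abstract}

\subjclass[2020]{60H15, 35Q35, 37A25}
\keywords{Surface quasi-geostrophic equation, critical dissipation, Malliavin
matrix, coupling, ergodicity}
\maketitle

\section{Introduction and main results}

The surface quasi-geostrophic (SQG) equation describes the temperature on the
boundary of a rapidly rotating stratified fluid. It is a standard model of
geophysical turbulence; see \cite{HPGS,CMT}. Ekman friction contributes the
damping $(-\Delta)^{1/2}$, which scales exactly like the transport term and is
therefore called critical. Statistical theories of this model presume that a
random force acting on a few large scales drives the flow to a single
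stationary state. The purpose of this paper is to prove this for the critical
equation, and also for a range of weaker dissipations.

We begin with what is known about the SQG equation. In the deterministic
critical case, global regularity was proved by Kiselev, Nazarov and Volberg
\cite{KNV} and by Caffarelli and Vasseur \cite{CaV}. Constantin and Vicol
\cite{CV} gave another proof, and Constantin, Tarfulea and Vicol \cite{CTV}
constructed a global attractor for a steady force. Dabkowski, Kiselev,
Silvestre and Vicol \cite{DKSV} extended global regularity to logarithmically
supercritical dissipation. For the unforced critical equation, Choi
\cite{Choi} obtained a gradient bound that is exponential in the amplitude.
For the stochastic equation with dissipation $(-\Delta)^\alpha$, R\"ockner, Zhu
and Zhu \cite{RZZ} constructed weak solutions and Markov selections for all
$\alpha\in(0,1)$. They proved ergodicity for $\alpha>1/2$ when sufficiently
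many modes are forced, and exponential ergodicity for $\alpha>2/3$ when the
noise is non-degenerate. The critical value $\alpha=1/2$ is not covered there,
and we know of no later result that settles it.

For the 2D Navier--Stokes equations, Hairer and Mattingly \cite{HM06,HM08}
proved ergodicity and exponential mixing with an additive noise in four
directions. Peng, Zhai and Zhang \cite{PZZ} treated a degenerate jump noise,
and Dong and Peng \cite{DP} treated a degenerate multiplicative Gaussian noise.
Constantin, Glatt-Holtz and Vicol \cite{CGV} proved unique ergodicity for the
fractionally dissipated Euler equations with sufficiently many forced modes.
In all these equations the velocity is one derivative smoother than the
transported quantity. The SQG equation has no such gain.

A further group of works derives mixing from approximate controllability of the
linearised equation. Kuksin, Nersesyan and Shirikyan \cite{KNS} did so for
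bounded noises. Lian, Liu and Lu \cite{LLL}, Liu and Lu \cite{LL}, and Liu, Lu
and Shi \cite{LLS} did so for equations with additive white noise. The
criterion of \cite{LLS} gives every polynomial rate. It assumes moments of the
logarithm of the amplification of errors, which are a main thing to be proved
here. It also assumes differentiability with respect to the Wiener path, which
Lipschitz intensities do not provide.

We consider on $\T^2=\R^2/2\pi\Z^2$ the equation
\begin{equation}\label{sqg}
\dd\theta+(u\cdot\nabla\theta+\cL\theta)\,\dd t
=\sum_{k\in\cZ_0}q_k(\theta)e_k\,\dd W_k,\qquad
u=R^\perp\theta:=\nabla^\perp(-\Delta)^{-1/2}\theta .
\end{equation}
Here $\cZ_0\subset\Z^2_*=\Z^2\setminus\{0\}$ is a set with $d<\infty$ elements
and the $W_k$ are independent standard Brownian motions. We put
$e_k(x)=\sin(k\cdot x)$ if $k$ is positive in the lexicographic order and
$e_k(x)=\cos(k\cdot x)$ otherwise. The space of mean-zero functions in
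$L^2(\T^2)$ is denoted by $H$, with norm $\|\cdot\|$. The mean-zero Sobolev
spaces are denoted by $H^s$, with norms
$\|\theta\|_s=\|(-\Delta)^{s/2}\theta\|$. The following three conditions are in
force in the whole paper.

\begin{condition}\label{c1}
The dissipation has the form
\[
\cL\theta(x)=\mathrm{p.v.}\int_{\R^2}\big(\theta(x)-\theta(x+y)\big)K(y)\,\dd y,
\]
where $K\ge0$ is even and $\int(1\wedge|y|^2)K(y)\,\dd y<\infty$. There are
$\kappa>0$ and $a\in[0,1/2)$ such that
\[
K(y)\ge\kappa\,\frac{\beta(|y|)}{|y|^3}\quad\text{for }0<|y|\le2\pi,
\qquad\text{where }\beta(s)=\big(\log(e+1/s)\big)^{-a}.
\]
\end{condition}

\begin{condition}\label{c2}
We have $\cZ_0=-\cZ_0$, the group generated by $\cZ_0$ is $\Z^2$, and $\cZ_0$
has two linearly independent elements of different lengths.
\end{condition}

This is the condition of \cite{HM06}. It holds for
$\cZ_0=\{\pm(1,0),\pm(1,1)\}$.

\begin{condition}\label{c3}
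There is $\aleph\ge1$ such that, for $k\in\cZ_0$ and $\theta,\theta'\in H$,
\[
\aleph^{-1}\le|q_k(\theta)|\le\aleph,\qquad
|q_k(\theta)-q_k(\theta')|\le\aleph\|\theta-\theta'\|.
\]
\end{condition}

We write $P_t(\theta_0,\cdot)$ for the law of the solution $\theta_t$ that
starts from $\theta_0$, and we set
\[
b=\frac1{1-a}\in[1,2),\qquad \Psi(s)=\exp\{-(\log s)^{2-2a}\},\quad s\ge1 .
\]
Since $2-2a>1$, the function $\Psi$ decays faster than every power. Our main
result is as follows.

\begin{theorem}\label{main}
Under Conditions \ref{c1}--\ref{c3}, the following statements hold.
\begin{itemize}
\item[(i)] For every $\theta_0\in H^4$, equation \eqref{sqg} has a unique
adapted solution with paths in $C([0,\infty);H^4)$.
\item[(ii)] There is exactly one invariant probability measure $\mu_*$ on
$H^4$. It satisfies $\int\|\theta\|_m^p\,\mu_*(\dd\theta)<\infty$ for all
$m,p\ge1$.
\item[(iii)] There are $C,c>0$, and $C_m>0$ for each integer $m\ge0$, such that
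\begin{equation}\label{rate}
\Big|\E f(\theta_t)-\int f\,\dd\mu_*\Big|\le C_m\exp\{-c(\log t)^{2-2a}\}
\end{equation}
for all $1$-Lipschitz $f:H^m\to\R$, all $\theta_0\in H^4$ and all
$t\ge C\log(2+\|\theta_0\|_\Li)$.
\end{itemize}
\end{theorem}

Part (i) is proved in Section \ref{s22}. Parts (ii) and (iii) rest on three
ingredients, which are put together in Section \ref{s5}: a Lyapunov structure
(Lemma \ref{lyap}), a weak form of irreducibility (Proposition \ref{irr}), and
the next proposition, which takes the place of a gradient estimate for $P_t$.
With the constants $K_1,K_2$ of Lemma \ref{lyap}, let
\begin{equation}\label{US}
U(\theta)=e^{K_1\|\theta\|_\Li^b}+(1+\|\theta\|_4)^{K_2},\qquad
S(\theta,\theta')=\log\frac1{\|\theta-\theta'\|}-32\big(U(\theta)+U(\theta')\big).
\end{equation}

\begin{proposition}[Asymptotic coupling]\label{coup}
There are $S_0,C,c>0$ with the following property. If $s\ge2$, $n\in\mathbb N$
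and $S(\theta_0,\theta_0')\ge S_0+s$, then $P_n(\theta_0,\cdot)$ and
$P_n(\theta_0',\cdot)$ have a coupling $(X,X')$ such that
\[
\PP\big(S(X,X')<S_0+n\big)\le C\Psi(s)^c .
\]
Its law can be chosen universally measurable in $(\theta_0,\theta_0')$.
\end{proposition}

\begin{example}
For $\nu>0$ and $\alpha\in[1/2,1)$, the operator $\cL=\nu(-\Delta)^\alpha$
satisfies Condition \ref{c1} with $a=0$. The case $\alpha=1/2$ is the critical
SQG equation. The kernel $K(y)=\kappa\beta(|y|)|y|^{-3}$ gives an operator with
symbol comparable to $|k|/\log^a(e+|k|)$, which is supercritical when $a>0$.
\end{example}

\begin{example}
Condition \ref{c3} holds for arbitrary non-zero constants $q_k$, that is, for
additive noise. It also holds for non-differentiable intensities such as
$q_k(\theta)=1+\min\{1,\|\theta\|\}$.
\end{example}

We now explain the proof. Let $J$ be the Jacobian of the solution over a unit
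time interval and $\cM$ the Malliavin matrix (see Section \ref{s23}). In
\cite{HM06}, quantitative lower bounds on $\cM$ are combined with moments of
$J$. The idea that we take from Dong and Peng \cite{DP}, who build on
\cite{PZZ}, is that a qualitative statement about $\cM$ suffices. One
differentiates in time an identity that holds exactly, using the forward
linearised equation. The roughness of the noise at a fixed time then separates
the Lie brackets. This shows that $\cM$ is almost surely injective, and
compactness makes the conclusion uniform on bounded sets. We carry this out in
Section \ref{s3} without any moments. The rest of \cite{DP} does use moments of
$J$, and we replace it by the following two steps.

First, we control the Sobolev norms of the solution, and hence $\log\|J\|$, by
$\exp\{C\cN^b\}$ and a term coming from the initial condition. Here $\cN$
counts the oscillations of a fixed size made by the noise, a device in the
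spirit of \cite{CLL}. The variable $\cN$ has a Gaussian tail. So $\log^+\|J\|$
has all moments when $b<2$, and this is where $a<1/2$ is used.

Second, we couple two solutions by shifting the noise. As in \cite{KNS,LLS},
the shift almost cancels the compact operator $J$. As in \cite{LLL,LLS}, we
follow the logarithm of the distance. The shift depends on the future of the
noise, and the coefficients are not differentiable. We therefore use only
finitely many deterministic shifts. Each is realised by an adapted feedback
with large gain (compare \cite{KS}), and one of them is selected at random by a
Lipschitz partition of unity on path space.

\begin{remark}
We do not obtain an exponential rate, and we do not claim that \eqref{rate} is
optimal. The case $a\ge1/2$ remains open, as does $\cL=(-\Delta)^\alpha$ with
$\alpha<1/2$.
\end{remark}

The paper is arranged as follows. Section \ref{s2} contains the estimates for
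the solutions and for the linearised equation. Section \ref{s3} treats the
Malliavin matrix. Proposition \ref{coup} is proved in Section \ref{s4}, and the
proof of Theorem \ref{main} is completed in Section \ref{s5}. The deterministic
regularity estimates and a compactness argument are given in the appendices.

\section{Preliminaries}\label{s2}

\subsection{Notation}

For $z\in\R^d$ let $Qz=\sum_{k\in\cZ_0}z_ke_k$. Let $\cX$ be the space of
continuous paths $Z:[0,1]\to\R^d$ with $Z_0=0$, equipped with the supremum norm
$|\cdot|_*$. Its subspace of $C^1$ paths is $\cX^1$. The ball
$\BB_R=\{\theta\in H^4:\|\theta\|_4\le R\}$ is always given the metric of $H$,
in which it is compact. We put
\[
B(\phi,\psi)=-R^\perp\phi\cdot\nabla\psi,\qquad
\tilde B(\phi,\psi)=B(\phi,\psi)+B(\psi,\phi).
\]
The letters $C,c$ denote positive constants that may change from line to line.
They depend only on $K,\kappa,a,\cZ_0,\aleph$ and on their subscripts.

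We have $0\le s\beta'(s)\le a\beta(s)$. Hence $\beta\le1$ is non-decreasing and
$\beta(s)/\sqrt s$ is non-increasing. Also $\beta(s)\ge cs^{1/4}$ on $(0,1]$.
The operator $\cL$ is the Fourier multiplier with symbol
$\lambda_k=\int(1-\cos k\cdot y)K(y)\,\dd y$. Restricting the integral to
$|y|\le1/|k|$ for the lower bound, we find
\begin{equation}\label{symbol}
c|k|^{3/4}\le\lambda_k\le C|k|^2 .
\end{equation}

\subsection{A priori estimates on the solutions}\label{s22}

For a continuous path $Z$ with $Z_0=0$, consider the deterministic equation
\begin{equation}\label{det}
\theta_t=\theta_0+\int_0^t\big(B(\theta_s,\theta_s)-\cL\theta_s\big)\dd s+QZ_t .
\end{equation}
The next lemma is proved in Appendix \ref{A}.

\begin{lemma}\label{reg}
For $\theta_0\in H^4$, equation \eqref{det} has a unique solution
$\theta_t=\Phi_t(\theta_0,Z)$ in $C([0,\infty);H^4)$. It is smooth in $x$ for
$t>0$. There are $\eps_0,\gamma,K_0>0$ such that the following hold.
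\begin{itemize}
\item[(i)] If $|Z_r-Z_s|\le\eps\le\eps_0$ for all $r\in[s,t]$, then
$\|\theta_t\|_\Li\le e^{-\gamma(t-s)}\|\theta_s\|_\Li+C\eps$.
\item[(ii)] The number $M=1+\sup_{t\le1}(\|\theta_t\|_\Li+|Z_t|)$ is bounded
when $\|\theta_0\|_\Li$ and $|Z|_*$ are bounded. For $t\in(0,1]$ and integers
$m\ge4$,
\[
\|\theta_t\|_m\le t^{-C_m}e^{C_mM^b},\qquad
\|\theta_t\|_4\le(1+\|\theta_0\|_4)^Ce^{CM^b}.
\]
\item[(iii)] Let $\Xi=\Xi(\theta_0,Z)=K_0(1+\sup_{t\le1}\|\theta_t\|_4)$. Then
$\sup_{t\le1}\|\nabla\theta_t\|_\Li\le\Xi$. If $\theta_0'\in H^4$, $t\le1$ and
$\sup_{s\le t}|Z_s'-Z_s|\le1$, then
\[
\|\Phi_t(\theta_0',Z')-\Phi_t(\theta_0,Z)\|
\le e^{\Xi}\Big(\|\theta_0'-\theta_0\|+\sup_{s\le t}|Z_s'-Z_s|\Big).
\]
\end{itemize}
\end{lemma}

A process $\theta$ solves \eqref{sqg} if and only if $\theta=\Phi(\theta_0,Z)$,
where $Z$ solves the finite-dimensional equation
\begin{equation}\label{sde}
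\dd Z_t=q\big(\Phi_t(\theta_0,Z)\big)\dd W_t,\qquad Z_0=0,\qquad
q=\mathrm{diag}(q_k)_{k\in\cZ_0}.
\end{equation}
By Lemma \ref{reg}, the coefficient is bounded, non-anticipative and Lipschitz
on bounded subsets of $\cX$. So \eqref{sde} has a unique strong solution
$Z^{\theta_0}$, which is also unique in law; see \cite[Chapter IX]{RY}.
Repeating this on successive unit intervals proves Theorem \ref{main}(i), and
uniqueness gives the Markov property.

\begin{lemma}\label{cont}
If $\theta_0',\theta_0\in H^4$ and $\theta_0'\to\theta_0$ in $H$, then
$\theta_t'\to\theta_t$ in $H$ for each $t$, and
$Z^{\theta_0'}\to Z^{\theta_0}$ in $\cX$, both in probability.
\end{lemma}

\begin{proof}
Put $\rho=\theta'-\theta$. We have
$\langle B(\theta',\theta')-B(\theta,\theta),\rho\rangle
=\langle B(\rho,\theta),\rho\rangle\le\|\nabla\theta\|_\Li\|\rho\|^2$. By
It\^o's formula,
$\|\rho_t\|^2\exp\{-\int_0^t(2\|\nabla\theta_s\|_\Li+C)\dd s\}$ is a
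supermartingale. This gives the first claim. The second follows from Doob's
inequality and Condition \ref{c3}.
\end{proof}

For a path $Z$, put $\tau_0=0$ and
$\tau_{i+1}=\inf\{t>\tau_i:|Z_t-Z_{\tau_i}|\ge\eps_0\}$, and define
\[
\cN(Z)=\min\{n\ge1:\tau_n\ge1\}.
\]
Applying Lemma \ref{reg}(i) between consecutive times $\tau_i$, we obtain
\begin{equation}\label{linf}
\|\theta_t\|_\Li\le e^{-\gamma t}\|\theta_0\|_\Li+C\cN\quad(t\le1),\qquad
M\le\|\theta_0\|_\Li+C\cN .
\end{equation}

\begin{lemma}\label{lyap}
There are $K_1,K_2,K_3>0$ such that the following hold, with $U$ as in
\eqref{US} and $Y(Z)=\exp\{K_3\cN(Z)^b\}$.
\begin{itemize}
\item[(i)] For all $\theta_0\in H^4$ and $Z\in\cX$,
\[
U(\Phi_1(\theta_0,Z))\le\tfrac12U(\theta_0)+Y(Z),\qquad
\Xi(\theta_0,Z)\le U(\theta_0)+Y(Z).
\]
\item[(ii)] $\PP(Y(Z^{\theta_0})>s)\le C\Psi(s)^c$ for all $\theta_0\in H^4$ and
$s\ge1$. In particular $\E U(\theta_n)\le2^{-n}U(\theta_0)+C$.
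\item[(iii)] If $t\ge t(\theta_0):=1+\gamma^{-1}\log(2+\|\theta_0\|_\Li)$, then
$\E[U(\theta_t)+\|\theta_t\|_m^p]\le C_{m,p}$ for all $m,p\ge1$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) By Lemma \ref{reg}(ii), we can choose $K_2$ and then $C'$ so that
\[
\Xi\le(1+\|\theta_0\|_4)^{K_2}+e^{C'M^b},\qquad
(1+\|\theta_1\|_4)^{K_2}\le e^{C'M^b}.
\]
Let $y=\|\theta_0\|_\Li$. By \eqref{linf} and convexity,
$M^b\le2y^b+C\cN^b$ and $\|\theta_1\|_\Li^b\le e^{-\gamma}y^b+C\cN^b$. Take
$K_1=2e^\gamma C'$. For $K_3$ large, Young's inequality gives
\[
\max\big\{e^{C'M^b},\,e^{K_1\|\theta_1\|_\Li^b}\big\}
\le\exp\{e^{-\gamma}K_1y^b+C\cN^b\}\le\tfrac14e^{K_1y^b}+\tfrac12Y .
\]
Both inequalities in (i) follow.

(ii) Let $Z=Z^{\theta_0}$, with components $Z_k(t)$. For $\lambda>0$ the process
\[
e^{-\lambda^2\aleph^2t/2}\sum_{k\in\cZ_0}
\cosh\big(\lambda(Z_k(\tau_i+t)-Z_k(\tau_i))\big),\qquad t\ge0,
\]
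is a supermartingale. Optional stopping yields
$\E[e^{-\lambda^2\aleph^2(\tau_{i+1}-\tau_i)/2}\,|\,\mathcal F_{\tau_i}]
\le2d\,e^{-\lambda\eps_0/\sqrt d}$. With
$\lambda=n\eps_0/(\aleph^2\sqrt d)$ we get
\begin{equation}\label{gauss}
\PP(\cN>n)=\PP(\tau_n<1)
\le e^{\lambda^2\aleph^2/2}(2d)^ne^{-n\lambda\eps_0/\sqrt d}\le Ce^{-cn^2}.
\end{equation}
Since $2/b=2-2a$, this is the tail bound for $Y$. Thus $\E Y\le C$, and the
bound on $\E U(\theta_n)$ follows from (i).

(iii) Cut $[0,t-1]$ into unit intervals, starting from the right end; the
leftmost one may be shorter. By \eqref{linf},
$\|\theta_{t-1}\|_\Li\le1+C\sum_{i\ge0}e^{-\gamma i}\cN_i$, where each $\cN_i$
satisfies \eqref{gauss}. By Jensen's inequality and \eqref{linf}, the quantity
$M$ of the interval $[t-1,t]$ satisfies $\E e^{cM^2}\le C$. As $b<2$, the claim
follows from Lemma \ref{reg}(ii).
\end{proof}

\subsection{The linearised equation and the Malliavin matrix}\label{s23}

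Fix $(\theta_0,Z)\in H^4\times\cX$ and let $\theta=\Phi(\theta_0,Z)$. For
$0\le s\le t\le1$, let $J_{s,t}$ be the solution operator of
\begin{equation}\label{lin}
\partial_t\xi=-\cL\xi+\tilde B(\theta_t,\xi).
\end{equation}
Integration by parts and the embedding $H^4\subset C^2$ give
\begin{equation}\label{bil}
|\langle\tilde B(\theta,\xi),\xi\rangle_{H^j}|\le C\|\theta\|_4\|\xi\|_j^2
\quad(j=-1,0,1),\qquad
\|\tilde B(\theta,\xi)\|_{-1}\le C\|\theta\|_3\|\xi\| .
\end{equation}
(For $j=-1$, write $\xi=-\Delta\phi$ and use
$|\langle\Delta\phi,u\cdot\nabla\phi\rangle|\le\|\nabla u\|_\Li\|\phi\|_1^2$.)
By the Galerkin method, $J_{s,t}$ is well defined and Duhamel's formula holds.
Moreover $J_{s,t}$ is bounded on $H^{-1}$, $H$ and $H^1$, with norms controlled
by $\sup_t\|\theta_t\|_4$. We put $J=J_{0,1}$ and define $\cA$ and the
symmetric operator $\cM$ by
\[
\cA g=\int_0^1J_{s,1}Q\dot g_s\,\dd s\quad(g\in\cX^1),\qquad
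\langle\cM\phi,\phi\rangle
=\sum_{j\in\cZ_0}\int_0^1\langle J_{s,1}e_j,\phi\rangle^2\,\dd s .
\]
When $q_k\equiv1$, $\cM$ is the Malliavin matrix of $\theta_1$. In general it
corresponds to variations of the integrated noise $Z$, and it involves no
derivative of $q$.

\begin{lemma}\label{jac}
Let $R>0$, $g\in\cX^1$ and $\mathbb D_R=\BB_R\times\{Z\in\cX:|Z|_*\le R\}$.
\begin{itemize}
\item[(i)] The operator $J$ is compact on $H$, and $\|J\|\le e^\Xi$.
\item[(ii)] The operator $J$ (in operator norm) and the vector $\cA g\in H$ are
uniformly continuous functions of $(\theta_0,Z)\in\mathbb D_R$.
\item[(iii)] Let $(\theta_0,Z)\in\mathbb D_R$ and
$\theta_0'=\theta_0+r\xi\in\BB_R$, where $\|\xi\|=1$ and
$0<r\le(1+|g|_*)^{-1}$. If $|Z'-Z-rg|_*\le r^{9/8}$, then
\[
\|\Phi_1(\theta_0',Z')-\Phi_1(\theta_0,Z)-r(J\xi+\cA g)\|\le C_{R,g}\,r^{9/8}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma \ref{reg}(ii), the solutions of \eqref{det} are uniformly bounded in
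$H^4$ for data in any set $\mathbb D_R$.

(i) The energy estimate in $H$ and \eqref{symbol} give $\|J\|\le e^\Xi$ and
$\int_0^1\|J_{0,s}\xi\|_{3/8}^2\dd s\le C_R\|\xi\|^2$. By interpolation,
$J_{s,1}$ is bounded on $H^{3/8}$. Averaging $J=J_{s,1}J_{0,s}$ over $s$, we get
$\|J\xi\|_{3/8}\le C_R\|\xi\|$.

(ii) Let $\theta',J'$ correspond to a second point of $\mathbb D_R$, and put
$\varrho=\sup_t\|\theta'_t-\theta_t\|_3$. By Lemma \ref{reg}(iii) and
interpolation, $\varrho\to0$ uniformly as the distance between the two points
tends to zero. The difference $(J'_{s,t}-J_{s,t})\xi$ solves \eqref{lin} for
$\theta'$, with zero initial value and source
$\tilde B(\theta_t'-\theta_t,J_{s,t}\xi)$. By \eqref{bil},
\[
\|(J'_{s,1}-J_{s,1})\xi\|_{-1}\le C_R\,\varrho\,\|\xi\| .
\]
It remains to interpolate this with the $H^{3/8}$ bound on $J\xi$ and the $H^1$
bound on $J_{s,1}e_j$.

(iii) By Lemma \ref{reg}(iii), replacing $Z'$ with $Z+rg$ costs
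$C_{R,g}r^{9/8}$. The difference
$\rho=\Phi(\theta_0',Z+rg)-\Phi(\theta_0,Z)$ satisfies
$\|\rho_t\|\le C_{R,g}r$ and solves \eqref{lin} with source
$rQ\dot g+B(\rho,\rho)$. Since
\[
\|B(\rho,\rho)\|\le C\|\rho\|\,\|\rho\|_3
\le C\|\rho\|^{5/4}\|\rho\|_4^{3/4}\le C_{R,g}r^{5/4},
\]
the claim follows from Duhamel's formula.
\end{proof}

\section{The injectivity of the Malliavin matrix}\label{s3}

This section contains two propositions. They are the counterparts of
Propositions 3.1 and 3.2 in \cite{DP}.

\begin{proposition}\label{inj}
For every $\theta_0\in H^4$, the operator $\cM$ evaluated at
$(\theta_0,Z^{\theta_0})$ is almost surely injective. Consequently
$\cA(\cX^1)$ is almost surely dense in $H$.
\end{proposition}

The coupling requires a version that is uniform in $\theta_0$. For a finite set
$\cG\subset\cX^1$, let
\[
\mathfrak e_\cG(\theta_0,Z)=\sup_{\|\xi\|\le1}\ \min_{g\in\cG}\|J\xi+\cA g\| .
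\]

\begin{proposition}\label{unif}
For all $R,\eps>0$ there is a finite set $\cG\subset\cX^1$, containing $0$,
such that
\[
\sup_{\theta_0\in\BB_R}
\PP\big(\mathfrak e_\cG(\theta_0,Z^{\theta_0})\ge\eps\big)\le\tfrac18 .
\]
\end{proposition}

Proposition \ref{unif} is deduced from Proposition \ref{inj} in Appendix
\ref{B}. For Proposition \ref{inj} we need two lemmas. The first plays the role
that the law of the iterated logarithm plays in \cite{DP}. We write
$Z=Z^{\theta_0}$.

\begin{lemma}\label{rough}
There is an event $\Omega_0$ of probability one on which the following holds.
If $s\in[0,1)$ is rational, $\alpha\in\mathbb C^d$, and
$\alpha\cdot(Z_t-Z_s)=O(t-s)$ as $t\downarrow s$, then $\alpha=0$.
\end{lemma}

\begin{proof}
We may fix $s$ and consider only real $\alpha$. Let $\Gamma_n$ be the
$d\times d$ matrix with rows $\sqrt n\,(Z_{s+i/n}-Z_{s+(i-1)/n})$,
$1\le i\le d$. Let $G_n$ be the same matrix formed from $W$; its entries are
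independent standard Gaussian variables. By the It\^o isometry and the
continuity of $t\mapsto q(\theta_t)$, we have $\Gamma_n-G_nq(\theta_s)\to0$ in
probability. Since $|q_k|\ge\aleph^{-1}$, the smallest singular value of
$\Gamma_n$ exceeds $n^{-1/4}$ with probability tending to one. Almost surely,
this happens for infinitely many $n$. For such $n$ and any $\alpha$ as in the
statement, $|\alpha|\le n^{1/4}|\Gamma_n\alpha|=O(n^{-1/4})$.
\end{proof}

We extend $J_{s,t}$ linearly, and $\tilde B$ and $\langle\cdot,\cdot\rangle$
bilinearly, to complex functions. For $E_k=e^{ik\cdot x}$, a direct computation
gives
\begin{equation}\label{bracket}
\tilde B(E_j,E_k)=(j^\perp\cdot k)\Big(\frac1{|j|}-\frac1{|k|}\Big)E_{j+k}.
\end{equation}

\begin{lemma}\label{step}
On $\Omega_0$ the following holds for all $\phi\in H$ and $k\in\Z^2_*$. If
$\langle J_{s,1}E_k,\phi\rangle=0$ for all $s\in[0,1]$, then
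$\langle J_{s,1}\tilde B(E_j,E_k),\phi\rangle=0$ for all $s\in[0,1]$ and
$j\in\cZ_0$.
\end{lemma}

\begin{proof}
For $\psi\in H^2$, the function $t\mapsto J_{s,t}\psi-\psi$ solves \eqref{lin}
with source $-\cL\psi+\tilde B(\theta_t,\psi)$. Hence
\begin{equation}\label{fwd}
J_{s,1}\psi=\psi+\int_s^1J_{r,1}\big(-\cL\psi+\tilde B(\theta_r,\psi)\big)\dd r .
\end{equation}
In particular $s\mapsto J_{s,1}$ is Lipschitz as an operator from $H^2$ to $H$,
and strongly continuous on $H$. Take $\psi=E_k$, pair \eqref{fwd} with $\phi$
and differentiate in $s$. Since $\cL E_k=\lambda_kE_k$, we obtain
\[
\langle J_{s,1}\tilde B(\theta_s,E_k),\phi\rangle=0,\qquad s\in[0,1].
\]
Subtracting this identity at two times $s<t$ gives
\[
\langle J_{s,1}\tilde B(\theta_t-\theta_s,E_k),\phi\rangle
=\langle(J_{s,1}-J_{t,1})\tilde B(\theta_t,E_k),\phi\rangle=O(t-s),
\]
because $\tilde B(\theta_t,E_k)$ is bounded in $H^2$. By \eqref{det},
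$\theta_t-\theta_s=Q(Z_t-Z_s)+O(t-s)$ in $H^2$. Therefore
\[
\alpha\cdot(Z_t-Z_s)=O(t-s),\qquad\text{where }
\alpha_j=\langle J_{s,1}\tilde B(e_j,E_k),\phi\rangle .
\]
Lemma \ref{rough} gives $\alpha=0$ for rational $s$, and continuity gives it
for all $s$. Finally, $E_j$ is a linear combination of $e_j$ and $e_{-j}$, and
$\cZ_0$ is symmetric.
\end{proof}

\begin{proof}[Proof of Proposition \ref{inj}]
We use the following fact from \cite[Proposition 4.4]{HM06}. Assume Condition
\ref{c2}. Let $\cZ\subset\Z^2_*$ contain $\cZ_0$, and suppose that $k+j\in\cZ$
whenever $k\in\cZ$, $j\in\cZ_0$, $j^\perp\cdot k\ne0$ and $|j|\ne|k|$. Then
$\cZ=\Z^2_*$.

Work on $\Omega_0$ and let $\cM\phi=0$. The set
\[
\cZ=\{k\in\Z_*^2:\langle J_{s,1}E_k,\phi\rangle=0\text{ for all }s\in[0,1]\}
\]
contains $\cZ_0$. By Lemma \ref{step} and \eqref{bracket}, it has the closure
property above. Thus $\cZ=\Z^2_*$, and taking $s=1$ shows that $\phi=0$. Any
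vector orthogonal to $\cA(\cX^1)$ lies in the kernel of $\cM$, which gives the
second claim.
\end{proof}

\section{Proof of Proposition \ref{coup}}\label{s4}

In this section $\theta_0\ne\theta_0'$ are elements of $H^4$, and
\[
r=\|\theta_0'-\theta_0\|,\qquad\xi=(\theta_0'-\theta_0)/r,\qquad
Z=Z^{\theta_0},\qquad\theta=\Phi(\theta_0,Z).
\]
Unless we say otherwise, $\Xi$, $J$ and $\cA$ are evaluated at $(\theta_0,Z)$.

\subsection{The tracking of a deterministic shift}

For multiplicative noise, the laws of $Z+rg$ and $Z^{\theta_0'}$ may be
mutually singular, because the quadratic variations do not match. A correction
much smaller than $r$ removes this obstruction.

\begin{lemma}\label{track}
For $g\in\cX^1$ there are $r_g,C_g>0$, independent of $\theta_0$ and
$\theta_0'$, with the following property. If $r\le r_g$, there is a continuous
process $\tilde Z^g$, adapted to the filtration of $W$, such that
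\begin{gather}
\|\mathrm{Law}(\tilde Z^g)-\mathrm{Law}(Z^{\theta_0'})\|_{TV}\le C_gr^{5/8},
\label{t1}\\
\PP\big(|\tilde Z^g-Z-rg|_*>r^{9/8},\ e^\Xi\le r^{-1/32}\big)\le Cr .\label{t2}
\end{gather}
\end{lemma}

\begin{proof}
Write $\tilde\theta=\Phi(\theta_0',\tilde Z^g)$ and $\zeta=\tilde Z^g-Z-rg$.
Define $\tilde Z^g$ by $\tilde Z^g_0=0$ and
\[
\dd\tilde Z^g_t=q(\tilde\theta_t)\dd W_t+h_t\,\dd t,\qquad
h_t=\mathbf 1_{\{t<\tau\}}\big(r\dot g_t-r^{-1/2}\zeta_t\big),
\]
where
\[
\tau=1\wedge\inf\big\{t:|\zeta_t|\ge r^{9/8}\ \text{ or }\
\|\tilde\theta_t-\theta_t\|\ge r^{15/16}\big\}.
\]
This equation is solved like \eqref{sde}, first up to $\tau$ and then after
$\tau$.

We have $|q(\tilde\theta_t)^{-1}h_t|\le C_gr^{5/8}$. By Girsanov's theorem and
Pinsker's inequality, the process $W+\int_0^\cdot q(\tilde\theta)^{-1}h\,\dd t$
is a Brownian motion under a measure within total variation distance
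$C_gr^{5/8}$ of $\PP$. Under that measure, $\tilde Z^g$ solves \eqref{sde} for
the initial condition $\theta_0'$. Uniqueness in law gives \eqref{t1}.

Before time $\tau$ we have
$\dd\zeta=-r^{-1/2}\zeta\,\dd t+(q(\tilde\theta)-q(\theta))\dd W$, and the
diffusion coefficient is at most $Cr^{15/16}$. By It\^o's formula, the drift of
$|\zeta|^{24}$ is at most
\[
-24r^{-1/2}|\zeta|^{24}+Cr^{15/8}|\zeta|^{22}
\le Cr^{-1/2}\big(r^{19/8}\big)^{12}=Cr^{28}.
\]
Hence $\PP(|\zeta_\tau|\ge r^{9/8})\le Cr^{28}/r^{27}=Cr$. If
$e^\Xi\le r^{-1/32}$ and $r$ is small, Lemma \ref{reg}(iii) gives
\[
\|\tilde\theta_\tau-\theta_\tau\|\le(2+|g|_*)r^{31/32}<r^{15/16}.
\]
If in addition $|\zeta_\tau|<r^{9/8}$, then $\tau=1$ and
$|\zeta|_*\le r^{9/8}$. This proves \eqref{t2}.
\end{proof}

\subsection{The choice of the shift and the estimate over one step}

In the next lemma it is essential that $C_0$ and $c_0$ do not depend on $A$.

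\begin{lemma}\label{one}
There are $C_0\ge1$ and $c_0>0$ with the following property. For every $A>0$
there is $S_0\ge2$ such that, if $S:=S(\theta_0,\theta_0')\ge S_0$, then
$P_1(\theta_0,\cdot)$ and $P_1(\theta_0',\cdot)$ have a coupling $(X,X')$ for
which $\Delta=S(X,X')-S$ satisfies
\begin{equation}\label{onestep}
\PP(\Delta<A)\le\tfrac12,\qquad
\PP(\Delta<-s)\le C_0\Psi(s)^{c_0}\quad\text{for }1\le s<S .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: constants.} By Lemma \ref{lyap}(ii) there are $c_0,s_1>0$ such
that, for every initial condition,
\begin{equation}\label{Ytail}
\PP(Y>s/68)\le C\Psi(s)^{2c_0}\quad(s\ge1),\qquad\PP(Y>s_1/2)\le\tfrac1{16}.
\end{equation}
Put $A'=A+34s_1$ and $\eps=\frac14e^{-A'}$. Choose $R$ such that
$\{15U\le A'\}\subset\BB_R$, and let $\cG$ be given by Proposition \ref{unif}.
Since $q$ is bounded, Kolmogorov's criterion gives a compact set
$\cC\subset\cX$ with $\PP(Z\notin\cC)\le1/8$ for every $\theta_0$.

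By Lemma \ref{jac}(ii) there is $\varrho\in(0,1)$ with the following property.
When the path moves by at most $2\varrho$ from a point of $\cC$, the vector
$J\xi+\cA g$ moves by at most $\eps$, uniformly in $\theta_0\in\BB_R$,
$\|\xi\|\le1$ and $g\in\cG$. Let $Z^{(1)},\dots,Z^{(n)}\in\cC$ be a
$\varrho$-net of $\cC$. Define functions on $\cX$ by
\[
\chi_i=1\wedge\big(2-|\cdot-Z^{(i)}|_*/\varrho\big)^+,\qquad
\psi_i=\chi_i\prod_{1\le j<i}(1-\chi_j),\qquad
\psi_0=\prod_{j=1}^n(1-\chi_j).
\]
Then $\psi_0,\dots,\psi_n$ form a Lipschitz partition of unity, and $\psi_0=0$
on $\cC$. All these objects depend on $A$ but not on $\theta_0,\theta_0'$.
Since $r\le e^{-S_0}$, we can make $r$ as small as we wish by increasing $S_0$.

\emph{Step 2: the coupling.} Let $\bar U=U(\theta_0)+U(\theta_0')$ and
$g_0=0$. We define $g_1,\dots,g_n$ as follows.

\textbf{Case 1:} $15\bar U\le A'$. Then $\theta_0,\theta_0'\in\BB_R$. Let
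$g_i\in\cG$ minimise $\|J\xi+\cA g\|$, where $J$ and $\cA$ are evaluated at
$(\theta_0,Z^{(i)})$.

\textbf{Case 2:} $15\bar U>A'$. Let $g_i=0$ for all $i$.

In both cases the $g_i$ are deterministic. On an extension of the probability
space, choose an index $I$ with $\PP(I=i\,|\,W)=\psi_i(Z)$, and put
$\tilde Z=\tilde Z^{g_I}$. Let
\[
\Omega_1=\big\{|\tilde Z^g-Z-rg|_*\le r^{9/8}\text{ for all }g\in\cG\big\}.
\]
We have $\Xi\le\bar U+Y(Z)$ and $\log(1/r)=S+32\bar U$. Thus $e^\Xi>r^{-1/32}$
implies $Y(Z)>S/32$. By \eqref{t2} and \eqref{Ytail},
$\PP(\Omega_1^c)\le C_Ar+C\Psi(S)^{2c_0}$.

For a Borel set $E\subset\cX$,
\[
\PP(\tilde Z\in E)=\sum_{i=0}^n\E\big[\psi_i(Z)\mathbf 1_E(\tilde Z^{g_i})\big].
\]
Replace $\psi_i(Z)$ with $\psi_i(\tilde Z^{g_i})$. Since $\psi_i$ is Lipschitz,
the error is at most $C_A(r+\PP(\Omega_1^c))$. Next, replace $\tilde Z^{g_i}$
with $Z^{\theta_0'}$. By \eqref{t1}, the error is at most $C_Ar^{5/8}$. Since
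$\sum_i\psi_i=1$, the resulting sum is $\PP(Z^{\theta_0'}\in E)$. By maximal
coupling, a further extension of the space carries a path $Z'$, with the law of
$Z^{\theta_0'}$, such that $F=\Omega_1^c\cup\{Z'\ne\tilde Z\}$ satisfies
\begin{equation}\label{fail}
\PP(F)\le C_A\big(e^{-5S/8}+\Psi(S)^{2c_0}\big)
\le\min\big\{\tfrac18,\Psi(S)^{c_0}\big\}.
\end{equation}
The last inequality holds when $S_0$ is large. We set $X=\Phi_1(\theta_0,Z)$
and $X'=\Phi_1(\theta_0',Z')$.

\emph{Step 3: the distance.} Work outside $F$ and let $r'=\|X-X'\|$. If
$g_I=0$, Lemma \ref{reg}(iii) gives $r'\le2re^\Xi$. In Case 1 with $I\ge1$, we
have $|Z-Z^{(I)}|_*\le2\varrho$. Using the definition of $\varrho$ twice, and
Lemma \ref{jac}(iii) with $r$ small, we get
\begin{equation}\label{contr}
r'\le r\big(\|J\xi+\cA g_I\|+\eps\big)
\le r\Big(\min_{g\in\cG}\|J\xi+\cA g\|+3\eps\Big).
\end{equation}
Since $0\in\cG$ and $\|J\|\le e^\Xi$, this is again at most $2re^\Xi$.

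\emph{Step 4: conclusion.} Put $\bar Y=Y(Z)+Y(Z')$. By Lemma \ref{lyap}(i) and
Step 3, outside $F$ we have
\begin{equation}\label{Delta}
\Delta\ge\log(r/r')+16\bar U-32\bar Y\ge15\bar U-34\bar Y .
\end{equation}
Hence $\PP(\Delta<-s)\le\PP(F)+\PP(\bar Y>s/34)$. By \eqref{Ytail} and
\eqref{fail}, this gives the second inequality in \eqref{onestep}, with $C_0$
independent of $A$.

Now consider the event on which $F$ does not occur, $\bar Y\le s_1$ and, in
Case 1, also $Z\in\cC$ and $\mathfrak e_\cG(\theta_0,Z)<\eps$. Its complement
has probability at most $4\cdot\frac18$. On this event, in Case 2,
\eqref{Delta} gives $\Delta\ge A$. In Case 1 we have $I\ge1$, so \eqref{contr}
gives $\log(r/r')\ge A'$, and again $\Delta\ge A$.
\end{proof}

\subsection{Proof of Proposition \ref{coup}}

Let $\pi(s)=\min\{\frac12,C_0\Psi(s\vee1)^{c_0}\}$ for $s\ge0$, and put
$A=4+2\int_0^\infty\pi(s)\dd s$. Let $\eta,\eta_1,\eta_2,\dots$ be independent
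and identically distributed, with
\[
\PP(\eta=A)=\tfrac12,\qquad\PP(\eta<-s)=\pi(s)\quad(s\ge0).
\]
Then $\E\eta=2$. Apply Lemma \ref{one} with this $A$. By \eqref{onestep}, the
variable $(S+\Delta)^+$ stochastically dominates $(S+\eta)^+$.

The triples consisting of $\theta_0$, $\theta_0'$ and a coupling that satisfies
\eqref{onestep} form a Borel set. By the Jankov--von Neumann theorem
\cite[Theorem 18.1]{Ke}, the coupling can be chosen universally measurable in
$(\theta_0,\theta_0')$. Let $(X_n,X_n')$ be the Markov chain that uses this
coupling when $S_0\le S<\infty$, the identical coupling on the diagonal, and
the independent coupling when $S<S_0$.

Put $\Sigma_k=\eta_1+\dots+\eta_k$ and
\[
p_n(s)=\PP(s+\Sigma_k\ge k\text{ for }0\le k\le n).
\]
The function $p_n$ is non-decreasing and vanishes for $s<0$. For $s\ge0$ it
satisfies $p_{n+1}(s)=\E p_n(s-1+\eta)$. By the Markov property and the
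domination above, induction on $n$ gives
\[
\PP\big(S(X_n,X_n')\ge S_0+j+n\big)\ge p_n\big(S(\theta_0,\theta_0')-S_0-j\big)
\qquad\text{for all integers }j\ge0 .
\]
We take $j=0$, and it remains to bound $1-p_n(s)$.

For a fixed $k$, truncate $\eta_1,\dots,\eta_k$ from below at $-(k+s)^{1/4}$.
This does not decrease their mean. Hoeffding's inequality then gives
\[
\PP(s+\Sigma_k<k)\le k\,\pi\big((k+s)^{1/4}\big)+e^{-c\sqrt{k+s}} .
\]
Now $\Psi(s^{1/4})$ is a fixed positive power of $\Psi(s)$, and $\Psi$ decays
faster than every power of $s$. Summing over $k\ge1$ therefore gives
$1-p_n(s)\le C\Psi(s)^c$. \qed

\section{Proof of irreducibility and of the main theorem}\label{s5}

The small ball argument below is the one used in \cite[Section 5]{DP}.

\begin{proposition}[Weak form of irreducibility]\label{irr}
Let $R_*=1+2e^{K_3}$. For all $R,\eps>0$ there are $T\in\mathbb N$ and $p>0$
such that
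\[
\PP\big(\|\theta_T\|\le\eps,\ U(\theta_T)\le R_*\big)\ge p
\qquad\text{whenever }U(\theta_0)\le R .
\]
\end{proposition}

\begin{proof}
The components of $Z=Z^{\theta_0}$ are orthogonal continuous martingales, with
quadratic variations between $\aleph^{-2}t$ and $\aleph^2t$. By Knight's
theorem \cite[Chapter V, Theorem 1.9]{RY}, they are time changes of independent
Brownian motions. So, for all $T,\delta>0$, the event
$\{\sup_{t\le T}|Z_t|\le\delta\}$ has probability bounded below uniformly in
$\theta_0$.

Let $\delta<\eps_0/2$. On this event $\cN=1$ on each unit interval. Lemmas
\ref{reg}(i) and \ref{lyap}(i) give
\[
\|\theta_T\|_\Li\le e^{-\gamma T}\|\theta_0\|_\Li+C\delta,\qquad
U(\theta_T)\le2^{-T}R+2e^{K_3}.
\]
It suffices to take $T$ large and $\delta$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii) and (iii)]
By Lemma \ref{lyap}(iii), the laws $P_t(0,\cdot)$ with $t\ge t(0)$ are tight in
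$H^4$. By Lemma \ref{cont}, $P_tf$ is continuous on $H^4$ whenever $f$ is
bounded and Lipschitz on $H$, and such functions determine measures on $H^4$.
The Krylov--Bogoliubov argument therefore gives an invariant measure. Let
$\mu_*$ be any invariant measure. By Lemma \ref{lyap}(iii), truncation and
Fatou's lemma,
\[
\int\big(U(\theta)+\|\theta\|_m^p\big)\mu_*(\dd\theta)\le C_{m,p}.
\]
We prove \eqref{rate} for $\mu_*$; this also proves uniqueness.

Fix $s_*\ge2$ such that the bound in Proposition \ref{coup} is at most $1/2$
for $s=s_*$. By Lemma \ref{lyap}(ii), there is $R$ such that
$\PP(U(\theta_N)\le R)\ge1/2$ whenever $U(\theta_0)\le2^N$. Choose $\eps$ with
$\log\frac1{2\eps}-64R_*\ge S_0+s_*$. Let $T,p$ be given by Proposition
\ref{irr} for these $R$ and $\eps$.

Let $N\ge2$ be an integer, and call a pair of states \emph{close} if
$S\ge S_0+N$. We couple two solutions in rounds of length $2N+T$.
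\begin{itemize}
\item If the pair is close at the start of a round, we use Proposition
\ref{coup}. It is close at the end, except with probability $C\Psi(N)^c$.
\item Otherwise we run the two solutions independently for time $N+T$, and then
use the chain of Proposition \ref{coup} for time $N$. If $U\le2^N$ for both
initial states, the pair is close at the end with probability at least
$p_*=p^2/8$.
\end{itemize}

Let $t\ge C\log(2+\|\theta_0\|_\Li)$ with $C$ large. Let $N$ be the largest
integer with $N(2N+T)\le t/2$. Then $N\ge\max\{2,c\sqrt t\}$, and
$t_0=t-N(2N+T)\ge t(\theta_0)$. Start from the laws $P_{t_0}(\theta_0,\cdot)$
and $\mu_*$, and perform $N$ rounds. The expectation of $U$ stays bounded for
both components. So the probability $a_j$ that the pair is not close after $j$
rounds satisfies
\[
a_{j+1}\le(1-p_*)a_j+C\Psi(N)^c+C2^{-N}.
\]
Hence $a_N\le C\Psi(t)^c$.

The final pair $(X,X')$ is a coupling of $P_t(\theta_0,\cdot)$ and $\mu_*$. All
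Sobolev norms of $X$ and $X'$ have uniformly bounded moments. Therefore
\[
\E\|X-X'\|\le e^{-N}+Ca_N^{1/2},\qquad
\E\|X-X'\|_m\le\big(\E\|X-X'\|\big)^{1/2}\big(\E\|X-X'\|_{2m}\big)^{1/2},
\]
and \eqref{rate} follows.
\end{proof}

\appendix

\section{Proof of Lemma \ref{reg}}\label{A}

We use moduli of continuity as in \cite{KNV,DKSV}, let them depend on time as
in \cite{Ki}, and estimate finite differences pointwise as in \cite{CV,CTV}. We
need the dependence on $M$ in the presence of a force that depends on the
solution, so we give the argument in full.

Put $z=QZ$ and $v=\theta-z$. Equation \eqref{det} becomes
\begin{equation}\label{v}
\partial_tv+u\cdot\nabla v+\cL v=-u\cdot\nabla z-\cL z,\qquad u=R^\perp(v+z).
\end{equation}
Every norm of $z_t$ is bounded by a multiple of $|Z_t|$. Suppose that
$|Z|\le M$ with $M\ge1$. For real $s\ge4$, the Kato--Ponce commutator estimate
and \eqref{symbol} give
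\begin{equation}\label{loc}
\frac{\dd}{\dd t}\|v\|_s^2+c\|v\|_{s+3/8}^2
\le C_s(\|v\|_4+M)(\|v\|_s+M)\|v\|_s .
\end{equation}
The classical energy method \cite[Chapter 3]{MB} gives a unique local solution,
continuous in $H^4$, which extends as long as $\|v\|_4$ stays bounded. It
satisfies
\begin{equation}\label{short}
\|v_t\|_4\le2(\|\theta_0\|_4+M)\qquad\text{for }t\le c/(\|\theta_0\|_4+M).
\end{equation}
Repeated use of \eqref{loc} gains $3/8$ of a derivative each time. So for $t>0$
the function $v$ is $C^1$ in time with values in $C^\infty(\T^2)$.

Recall (see \cite{CTV}) that
$R^\perp w(x)=\mathrm{p.v.}\int_{[-\pi,\pi]^2}\cR(y)w(x+y)\dd y$. The kernel
$\cR$ is odd and periodic, with $|\cR(y)|\le C|y|^{-2}$ and
$|\nabla\cR(y)|\le C|y|^{-3}$ on $[-\pi,\pi]^2$. We write
$\delta_hv=v(\cdot+h)-v$, and $[v]$ for the $C^{1/2}$ seminorm.

\begin{lemma}\label{point}
Let $w\in H$ be smooth and attain its maximum at $x_0$. Put $D=\cL w(x_0)$.
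\begin{itemize}
\item[(i)] We have $w(x_0)+|R^\perp w(x_0)|\le CD$. For $0<\rho\le1$ we also
have $|R^\perp w(x_0)|\le C\rho^{1/2}D+C\rho^{-2}\|w\|_\Li$.
\item[(ii)] There are $r_0\in(0,1)$ and $C_1\ge1$ such that the following
holds. Let $\omega$ be non-decreasing, with $\omega(s)/\sqrt s$
non-increasing, and let $|\delta_yv|\le\omega(|y|)$ for all $y$. Suppose that
$w=\delta_hv$ with $0<r=|h|\le r_0$, and that $w(x_0)=\omega(r)$. Then
\[
\omega(r)+|R^\perp w(x_0)|\le C_1\frac r{\beta(r)}D .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $G(y)=w(x_0)-w(x_0+y)\ge0$. Since $\beta(s)/s$ is non-increasing, Condition
\ref{c1} gives
\begin{equation}\label{basic}
\int_{|y|\le\rho}\frac{G(y)}{|y|^2}\dd y\le\frac{\rho}{\kappa\beta(\rho)}D,
\qquad0<\rho\le2\pi .
\end{equation}

(i) The number $w(x_0)$ is the mean of $G$, and
$R^\perp w(x_0)=-\int\cR G\,\dd y$ because $\cR$ is odd. For the first claim,
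use \eqref{basic} with $\rho=2\pi$. For the second, split the integral at
$|y|=\rho$.

(ii) For any bounded periodic kernel $\varphi$, a change of variables gives
\begin{equation}\label{shift}
\int\varphi(y)w(x_0+y)\dd y
=\int\big(\varphi(y-h)-\varphi(y)\big)\,\delta_yv(x_0)\,\dd y .
\end{equation}
Moreover $|\delta_yv(x_0)|\le\omega(r)(1+|y|/r)^{1/2}$.

First let $\varphi$ be a standard mollifier supported in $|y|\le\rho$, where
$r\le\rho\le1$. Then \eqref{shift} is at most $C(r/\rho)^{1/2}\omega(r)$. This
is at most $\omega(r)/2$ when $\rho$ is a large fixed multiple of $r$, a choice
that is allowed if $r_0$ is small. Since $\varphi(y)\le C|y|^{-2}$,
\eqref{basic} yields
\[
\tfrac12\omega(r)\le\int\varphi\,G\,\dd y\le C\frac r{\beta(r)}D .
\]

Next split $\cR=\cR_1+\cR_2$ by a smooth radial cut-off, so that $\cR_1$ is odd
and supported in $|y|\le r$, and $|\nabla\cR_2(y)|\le C(r+|y|)^{-3}$. By
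\eqref{basic}, the contribution of $\cR_1$ to $R^\perp w(x_0)$ is at most
$CrD/\beta(r)$. By \eqref{shift}, the contribution of $\cR_2$ is at most
\[
Cr\,\omega(r)\int_{\R^2}(r+|y|)^{-3}(1+|y|/r)^{1/2}\dd y\le C\omega(r).\qedhere
\]
\end{proof}

In the next two lemmas, $v$ solves \eqref{v} on $[0,T]$ with $T\le1$, and
$M\ge1$ bounds $\|v\|_\Li$ and $|Z|$ on this interval.

\begin{lemma}\label{holder}
For $t_1\in(0,T]$ we have $[v_{t_1}]\le t_1^{-5/2}e^{CM^b}$.
\end{lemma}

\begin{proof}
Let $\ell_*=e^{-C_2M^b}$, where $C_2$ is a large constant. Put
$\tau=\frac12\min\{t_1,\ell_*^{1/5}\}$ and $t_0=t_1-\tau$. For
$\eps\in(0,\tau]$ and $t\in[t_0,t_1]$, define
\[
\ell=\ell(t)=(\eps+t-t_0)^5\le\ell_*,\qquad
\omega(t,s)=C_1^{-1}\beta(\ell)\log\big(1+\sqrt{s/\ell}\,\big).
\]
In the variable $s$, $\omega$ is increasing and $\omega/\sqrt s$ is decreasing.
We have $\beta(\ell)\min\{1,\sqrt{s/\ell}\}\le\beta(s)$, and $\beta(\ell(t))$
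is non-decreasing in $t$. Therefore
\begin{equation}\label{om}
s\,\partial_s\omega\le\frac{\beta(s)}{2C_1},\qquad
\partial_t\omega\ge-\frac{\dot\ell}{\ell}\,s\,\partial_s\omega
\ge-\frac52\ell^{-1/5}\omega .
\end{equation}
Since $b(1-a)=1$, for $C_2$ large we also have
\begin{equation}\label{big}
\omega(t,\sqrt\ell)\ge c\big(\log(1/\ell)\big)^{1-a}\ge cC_2^{1-a}M>2M .
\end{equation}

We claim that $|\delta_hv_t|<\omega(t,|h|)$ for all $h\ne0$ and
$t\in[t_0,t_1]$. For $|h|\ge\sqrt\ell$ this follows from \eqref{big}. For
$|h|\le\sqrt\ell$ we have $\omega(t,|h|)\ge2M|h|/\sqrt\ell$. So the claim holds
at $t_0$ once $\eps$ is small enough, depending on $\|\nabla v_{t_0}\|_\Li$.
Fix such an $\eps$. The claim also holds for all sufficiently small $|h|$,
uniformly in $t$, because $v$ is Lipschitz and $\omega\ge c_\eps\sqrt s$ near
$s=0$.

Suppose that the claim fails. Then there are a first time $t>t_0$, a point
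$x_0$ and a vector $h$ with $0<r=|h|<\sqrt\ell$ such that
$\delta_hv_t(x_0)=\omega(t,r)$. At this point
\[
\nabla v(x_0+h)=\nabla v(x_0)=\frac hr\,\partial_s\omega,\qquad
\partial_t\delta_hv(x_0)\ge\partial_t\omega .
\]
With $D=\cL\delta_hv(x_0)$, equation \eqref{v} gives
\begin{equation}\label{touch}
D\le-\partial_t\omega+|\delta_hR^\perp v|\,\partial_s\omega
+|\delta_hR^\perp z|\,\partial_s\omega+|\delta_h(u\cdot\nabla z+\cL z)|,
\end{equation}
where all terms are evaluated at $x_0$ and $s=r$.

For $C_2$ large we have $\sqrt\ell\le\min\{r_0,1/M\}$, so Lemma
\ref{point}(ii) applies. Note that $r/\beta(r)\le C\sqrt r\le C\ell^{1/4}$. By
\eqref{om}, the first three terms on the right of \eqref{touch} are at most
$C\ell^{1/20}D$, $D/2$ and $CM$, respectively. For the last term we use
$\|u\|_\Li\le C([v]+M)\le C\ell^{-1/2}$. It is then at most
\[
CM|\delta_hu|+CMr(\|u\|_\Li+1)\le CM\ell^{1/4}D+CM .
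\]
Finally, $\beta(s)\omega(t,s)/s$ is non-increasing in $s$. So Lemma
\ref{point}(ii) and \eqref{big} give
\[
C_1D\ge\frac{\beta(\sqrt\ell)\,\omega(t,\sqrt\ell)}{\sqrt\ell}
\ge cM\ell^{-1/4}.
\]
Thus $D>0$, and \eqref{touch} implies $D\le D/2+CM\ell_*^{1/20}D$, with $C$
independent of $C_2$. This is impossible when $C_2$ is large.

The claim gives $[v_{t_1}]\le\ell(t_1)^{-1/2}\le\tau^{-5/2}$, which proves the
lemma.
\end{proof}

\begin{lemma}\label{sob}
For $t\in(0,T]$ and integers $m\ge4$ we have
$\|v_t\|_m\le t^{-C_m}e^{C_mM^b}$.
\end{lemma}

\begin{proof}
In this proof the constants may depend on $m$. Let $N=M+\sup_{[t/2,t]}[v]$.
Since $\operatorname{div}u=0$,
\[
\frac{\dd}{\dd t}\|v\|_m^2+c\|v\|_{m+3/8}^2
\le C\sum_{j=1}^m\int|\nabla^jR^\perp v|\,|\nabla^{m+1-j}v|\,|\nabla^mv|\,\dd x
+CM^2(1+\|v\|_m^2).
\]
For $1\le j\le m$ put $\sigma_j=(j-\frac12)/(m-\frac15)\in(0,1)$. Consider the
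Littlewood--Paley blocks of $\nabla^jv$ and $\nabla^jR^\perp v$ at frequency
$2^n$. They are bounded by $C2^{n(j-1/2)}N$ in $L^\infty$, and by
$C2^{n(j-m-3/8)}\|v\|_{m+3/8}$ in $L^2$. Since
$j-\frac12<\sigma_j(m-\frac18)$, the interpolated bounds are summable in $n$.
Hence
\[
\|\nabla^jv\|_{L^{2/\sigma_j}}+\|\nabla^jR^\perp v\|_{L^{2/\sigma_j}}
\le CN^{1-\sigma_j}\|v\|_{m+3/8}^{\sigma_j}.
\]
In particular $\|v\|_m\le CN\|v\|_{m+3/8}^{\sigma_m}$. Moreover
\[
\sigma_j+\sigma_{m+1-j}+\sigma_m=\frac{2m-1/2}{m-1/5}<2 .
\]
By the inequalities of H\"older and Young, $y=\|v\|_m^2$ satisfies on
$[t/2,t]$
\[
\dot y\le-c\|v\|_{m+3/8}^2+CN^C\le-cN^{-C}y^{1/\sigma_m}+CN^C .
\]
Since $1/\sigma_m>1$, it follows that $y(t)\le C(N/t)^C$, whatever the value of
$y(t/2)$. Lemma \ref{holder} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{reg}]
(i) Work on the interval of existence, and shift time so that $s=0$. Suppose
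that $|Z|\le\eps$. The function $\|v_t\|_\Li$ is locally Lipschitz for $t>0$.
Choose the sign in $w=\pm v_t$ and the point $x_0$ so that
$w(x_0)=\|v_t\|_\Li$. By \eqref{v}, for almost every $t$,
\begin{equation}\label{mp}
\frac{\dd}{\dd t}\|v\|_\Li\le-D+C\eps\big(|R^\perp w(x_0)|+\eps+1\big),
\qquad D=\cL w(x_0).
\end{equation}
If $\eps\le\eps_0$ with $\eps_0$ small, the first bound in Lemma
\ref{point}(i) shows that the right side is at most
$-\gamma\|v\|_\Li+C\eps$. This proves (i).

(ii) For arbitrary $\eps$, use the second bound in Lemma \ref{point}(i), with
$\rho$ small depending on $\eps$. The right side of \eqref{mp} is then at most
$C_\eps(1+\|v\|_\Li)$. So $M$ is bounded in terms of $\|\theta_0\|_\Li$ and
$|Z|_*$. Lemma \ref{sob}, applied with a constant multiple of $M$, shows that
the solution is global and gives the first estimate. The second estimate
follows from the first one and \eqref{short}.

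(iii) Let $\theta'=\Phi(\theta_0',Z')$, $\zeta=Q(Z'-Z)$ and
$\rho=\theta'-\theta-\zeta$. Then
\[
\partial_t\rho=-\cL(\rho+\zeta)+B(\theta',\rho+\zeta)+B(\rho+\zeta,\theta).
\]
We have $\langle B(\theta',\rho),\rho\rangle=0$. As long as $|Z'-Z|\le1$, we
also have $\|B(\theta',\zeta)\|\le C(\|\theta\|+\|\rho\|+1)|Z'-Z|$. Hence
\[
\frac{\dd}{\dd t}\|\rho\|\le C(1+\|\theta\|_4)\big(\|\rho\|+|Z'-Z|\big).
\]
Gronwall's inequality gives (iii) when $K_0$ is large.
\end{proof}

\section{Proof of Proposition \ref{unif}}\label{B}

Let $g_1,g_2,\dots$ be dense in $\cX^1$ for the $C^1$ norm. Put
$\cG_n=\{0,g_1,\dots,g_n\}$ and
\[
F_n=\big\{\theta_0\in\BB_R:\
\PP\big(\mathfrak e_{\cG_n}(\theta_0,Z^{\theta_0})\ge\eps\big)\ge\tfrac18\big\}.
\]
These sets decrease with $n$. Suppose that none of them is empty.

By Lemma \ref{jac}(ii), $\mathfrak e_{\cG_n}$ is continuous on
$\BB_R\times\cX$. By Lemma \ref{cont} and the portmanteau theorem, $F_n$ is
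closed. Since $\BB_R$ is compact, some $\theta_0$ belongs to every $F_n$.

For this $\theta_0$, Proposition \ref{inj} shows that $\{\cA g_i:i\ge1\}$ is
almost surely dense in $H$. The set $\{-J\xi:\|\xi\|\le1\}$ is compact by Lemma
\ref{jac}(i). Hence $\mathfrak e_{\cG_n}(\theta_0,Z^{\theta_0})\to0$ almost
surely. This contradicts $\theta_0\in\bigcap_nF_n$. So $F_n$ is empty for some
$n$, and we take $\cG=\cG_n$. \qed

\begin{thebibliography}{99}

\bibitem{CaV} L. Caffarelli and A. Vasseur, Drift diffusion equations with
fractional diffusion and the quasi-geostrophic equation, \emph{Ann. of Math.}
171 (2010), 1903--1930.

\bibitem{CLL} T. Cass, C. Litterer and T. Lyons, Integrability and tail
estimates for Gaussian rough differential equations, \emph{Ann. Probab.} 41
(2013), 3026--3050.

\bibitem{Choi} H. Choi, Global well-posedness of slightly supercritical SQG
equations and gradient estimate, \emph{Nonlinearity} 36 (2023).

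\bibitem{CGV} P. Constantin, N. Glatt-Holtz and V. Vicol, Unique ergodicity for
fractionally dissipated, stochastically forced 2D Euler equations,
\emph{Comm. Math. Phys.} 330 (2014), 819--857.

\bibitem{CMT} P. Constantin, A. Majda and E. Tabak, Formation of strong fronts
in the 2-D quasigeostrophic thermal active scalar, \emph{Nonlinearity} 7
(1994), 1495--1533.

\bibitem{CTV} P. Constantin, A. Tarfulea and V. Vicol, Long time dynamics of
forced critical SQG, \emph{Comm. Math. Phys.} 335 (2015), 93--141.

\bibitem{CV} P. Constantin and V. Vicol, Nonlinear maximum principles for
dissipative linear nonlocal operators and applications, \emph{Geom. Funct.
Anal.} 22 (2012), 1289--1321.

\bibitem{DKSV} M. Dabkowski, A. Kiselev, L. Silvestre and V. Vicol, Global
well-posedness of slightly supercritical active scalar equations,
\emph{Anal. PDE} 7 (2014), 43--72.

\bibitem{DP} Z. Dong and X. Peng, Ergodic and mixing properties of the 2D
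Navier--Stokes equations with a degenerate multiplicative Gaussian noise,
arXiv preprint, December 2024.

\bibitem{HM06} M. Hairer and J. C. Mattingly, Ergodicity of the 2D
Navier--Stokes equations with degenerate stochastic forcing, \emph{Ann. of
Math.} 164 (2006), 993--1032.

\bibitem{HM08} M. Hairer and J. C. Mattingly, Spectral gaps in Wasserstein
distances and the 2D stochastic Navier--Stokes equations, \emph{Ann. Probab.}
36 (2008), 2050--2091.

\bibitem{HPGS} I. Held, R. Pierrehumbert, S. Garner and K. Swanson, Surface
quasi-geostrophic dynamics, \emph{J. Fluid Mech.} 282 (1995), 1--20.

\bibitem{Ke} A. Kechris, \emph{Classical Descriptive Set Theory}, Springer,
1995.

\bibitem{Ki} A. Kiselev, Nonlocal maximum principles for active scalars,
\emph{Adv. Math.} 227 (2011), 1806--1826.

\bibitem{KNV} A. Kiselev, F. Nazarov and A. Volberg, Global well-posedness for
the critical 2D dissipative quasi-geostrophic equation, \emph{Invent. Math.}
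167 (2007), 445--453.

\bibitem{KNS} S. Kuksin, V. Nersesyan and A. Shirikyan, Exponential mixing for
a class of dissipative PDEs with bounded degenerate noise, \emph{Geom. Funct.
Anal.} 30 (2020), 126--187.

\bibitem{KS} A. Kulik and M. Scheutzow, Well-posedness, stability and
sensitivities for stochastic delay equations: a generalized coupling approach,
\emph{Ann. Probab.} 48 (2020), 3041--3076.

\bibitem{LLL} Z. Lian, R. Liu and K. Lu, Unique ergodicity for the projective
process of the 2D Navier--Stokes equation with nondegenerate noise,
arXiv:2608.18075.

\bibitem{LL} R. Liu and K. Lu, Spectral gap for the three-dimensional damped
cubic wave equation with degenerate noise, arXiv:2608.28459.

\bibitem{LLS} R. Liu, K. Lu and L. Shi, Polynomial mixing for the 3D damped
cubic nonlinear Schr\"odinger equation with degenerate noise, arXiv:2609.08645.

\bibitem{MB} A. Majda and A. Bertozzi, \emph{Vorticity and Incompressible
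Flow}, Cambridge University Press, 2002.

\bibitem{PZZ} X. Peng, J. Zhai and T. Zhang, Ergodicity for 2D Navier--Stokes
equations with a degenerate pure jump noise, arXiv:2405.00414.

\bibitem{RY} D. Revuz and M. Yor, \emph{Continuous Martingales and Brownian
Motion}, third edition, Springer, 1999.

\bibitem{RZZ} M. R\"ockner, R. Zhu and X. Zhu, Sub and supercritical stochastic
quasi-geostrophic equation, \emph{Ann. Probab.} 43 (2015), 1202--1273.

\end{thebibliography}

\end{document}
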